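\documentclass[twoside,12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bar{\overline}
\def\sub{\subseteq}
\def\a{{\mathfrak a}}
\def\b{{\mathfrak b}}
\def\c{{\mathfrak c}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\l{{\mathfrak l}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\r{{\mathfrak r}}
\def\u{{\mathfrak u}}
\def\z{{\mathfrak z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\O{{\mathbb O}}
\def\cJ{{\mathcal J}}
\def\cZ{{\mathcal Z}}
\def\cVA{{\mathcal{VA}}}
\def\ad{\operatorname{ad}}
\def\Ann{\operatorname{Ann}}
\def\Cone{\operatorname{Cone}}
\def\gr{\operatorname{gr}}
\def\Ind{\operatorname{Ind}}
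\def\Lie{\operatorname{Lie}}
\def\Prim{\operatorname{Prim}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}

\title[On associated varieties for arbitrary Lie algebras]{On associated varieties and completely prime primitive ideals in enveloping algebras of arbitrary Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be any finite dimensional Lie algebra over $\C$. We prove that the associated varieties of the primitive ideals of $U(\g)$ are exactly the asymptotic cones of the coadjoint orbits, and that each of these cones is the associated variety of a completely prime primitive ideal. For $\g$ algebraic we attach a canonical coadjoint orbit to every primitive ideal. This orbit determines the associated cycle up to a positive integer, and it determines the associated varieties of restricted and induced ideals and of annihilators of tensor products. We also extend the orbit method maps of Dixmier and Losev to all connected linear algebraic groups. The results are deduced from a description of the support of a primitive quotient over the $p$-centre after reduction modulo $p$.
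\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a finite dimensional Lie algebra over $\C$ and let $G$ be its adjoint algebraic group. Write $\Prim U(\g)$ for the set of primitive ideals of the enveloping algebra, and $\Prim^1 U(\g)$ for the subset of completely prime ones. The orbit method predicts that these sets are governed by the set $\g^*/G$ of coadjoint orbits. The most basic geometric invariant of an ideal $J$ is its associated variety $\cVA(J) \sub \g^*$, so one expects a formula for $\cVA(J)$ in terms of an orbit.

For $\g$ reductive there is by now a detailed theory. Joseph \cite{Jo} proved that the associated variety of a primitive ideal is the closure of one nilpotent orbit. Every nilpotent orbit arises from a completely prime primitive ideal of multiplicity one, the last cases being settled by Premet \cite{PrMF}. Losev \cite{LoOM} constructed a map $\g^*/G \to \Prim^1 U(\g)$. In the classical types its image consists of the ideals coming from one-dimensional representations of finite $W$-algebras, by a theorem of Topley \cite{To}. Goodwin, Topley and Westaway \cite{GTW}, who call these Losev--Premet ideals, showed that they are all induced from ideals attached to rigid orbits.

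Beyond the reductive case the primitive ideals are classified as a set: by the Dixmier map $f \mapsto I(f)$ for $\g$ solvable \cite[Chapter 6]{Di}, and by the work of Duflo \cite{Du} and M{\oe}glin--Rentschler \cite{MR} in general. These classifications use operations that do not respect the PBW filtration, so they do not yield the associated variety. Moreover, Joseph's theorem cannot hold verbatim. Take the oscillator algebra, with basis $h,x,y,z$ and nonzero brackets $[h,x]=x$, $[h,y]=-y$, $[x,y]=z$. The primitive ideal generated by $z-1$ and $h+xy$ has associated variety $\{z=xy=0\}$. This is reducible and is not an orbit closure. It is, however, the asymptotic cone of the coadjoint orbit $\{z=1,\ h+xy=0\}$.

Our main theorem says that this is what always happens. We write $\Cone(X)$ for the asymptotic cone of a subset $X \sub \g^*$; the definition is recalled in \S\ref{ss:notn}.

\begin{theorem}\label{T:main}
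Let $\g$ be a finite dimensional Lie algebra over $\C$ with adjoint algebraic group $G$.
\begin{enumerate}
\item[(a)] For every $J \in \Prim U(\g)$ there is a $G$-orbit $\O \sub \g^*$ with $\cVA(J) = \Cone(\O)$.
\item[(b)] For every $G$-orbit $\O \sub \g^*$ there is $J \in \Prim^1 U(\g)$ with $\cVA(J) = \Cone(\O)$.
\item[(c)] If $\g$ is solvable, then $\cVA(I(f)) = \Cone(G \cdot f)$ for every $f \in \g^*$.
\end{enumerate}
\end{theorem}

For algebraic Lie algebras the correspondences are canonical and control multiplicities. In the next statement $\cZ(J)$ is the associated cycle of $J$, and $\cZ(\O)$ is the cycle of the scheme-theoretic asymptotic cone of $\O$.

\begin{theorem}\label{T:alg}
Let $G$ be a connected linear algebraic group over $\C$ and let $\g = \Lie G$. There are canonical maps
$$
\kappa : \Prim U(\g) \to \g^*/G \qquad\text{and}\qquad \cJ : \g^*/G \to \Prim^1 U(\g)
$$
with the following properties.
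\begin{enumerate}
\item[(a)] $\cVA(J) = \Cone(\kappa(J))$, and $\cZ(J) = m(J)\,\cZ(\kappa(J))$ for a positive integer $m(J)$.
\item[(b)] If $J \sub J'$, then $\kappa(J') \sub \bar{\kappa(J)}$.
\item[(c)] $\cVA(\cJ(\O)) = \Cone(\O)$. The map $\cJ$ is Losev's map if $G$ is reductive, and is Dixmier's map if $G$ is solvable.
\item[(d)] If $\O$ is in the image of $\kappa$, then $\kappa(\cJ(\O)) = \O$ and $m(\cJ(\O)) = 1$. Every primitive ideal $J$ with $m(J)=1$ is completely prime.
\end{enumerate}
\end{theorem}

The image of $\kappa$ is described in \S\ref{ss:maps}. It consists of the nilpotent orbits if $G$ is reductive, and of all orbits if $G$ is unipotent. Thus (a) and (d) extend the theorems of Joseph and Premet to all algebraic Lie algebras. For $G$ unipotent they show that the Bernstein degree of $U(\g)/I(f)$ is the degree of the variety $G \cdot f$.

The orbit $\kappa(J)$ carries more information than its cone, and it obeys Kirillov's rules for the standard operations.

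\begin{theorem}\label{T:rules}
Let $G$ be a connected linear algebraic group over $\C$ and let $\g = \Lie G$.
\begin{enumerate}
\item[(a)] If $J \in \Prim U(\g)$ and $\h$ is any subalgebra of $\g$, then
$\cVA(J \cap U(\h)) = \Cone(\kappa(J)|_\h)$.
\item[(b)] If $H \sub G$ is a closed connected subgroup and $P \in \Prim U(\h)$, then
$$
\cVA(\Ind_\h^\g P) = \Cone\big(G \cdot \{\chi \in \g^* \mid \chi|_\h \in \kappa(P)\}\big).
$$
\item[(c)] If $E$ and $E'$ are $U(\g)$-modules with primitive annihilators $J$ and $J'$, then
$$
\cVA(\Ann(E \otimes E')) = \Cone(\kappa(J) + \kappa(J')).
$$
\end{enumerate}
\end{theorem}

For $\g$ reductive, (a) says that $\cVA(J \cap U(\h))$ is the closure of $\cVA(J)|_\h$ for every subalgebra $\h$, and (c) says that $\cVA(\Ann(E\otimes E'))$ is the closure of $\cVA(J)+\cVA(J')$. The first of these formulas fails for the Heisenberg subalgebra in the example above. So in general $\kappa(J)$ cannot be replaced by $\cVA(J)$.

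We outline the proof. In characteristic $p$ a quotient of the enveloping algebra is a finite module over the $p$-centre, and so it has a support in $\g^*$. This support is defined without a filtration, and its asymptotic cone is the associated variety (Lemma~\ref{L:cone}). Supports behave well under restriction and induction, and an elimination argument shows that both operations commute with reduction modulo almost all primes (Proposition~\ref{P:resind}). We can therefore follow the support through the classification of primitive ideals. The outcome is Theorem~\ref{T:supp}: when all the constants defining $J$ are specialized into the prime field $\F_p$, the support is the closure of $\kappa(J)$. Orbits outside the image of $\kappa$ are handled by specializing one constant to a root of $T^p-T-1$ instead. Non-algebraic Lie algebras are handled by Theorem~\ref{T:rules}(a).

We now indicate what is taken from earlier work. The theorems of Joseph and Losev for reductive groups are inputs, and we do not reprove them. The reduction procedure in \S\ref{ss:step} is the Mackey method of \cite{Di,Du,MR}, which already gives the equality of dimensions in Theorem~\ref{T:main}(a). Once Losev's map is available, this procedure suggests the definition of $\cJ$; the new content of our theorems is the determination of varieties and cycles. For $G$ reductive, the variety of an induced ideal was studied by Borho--Brylinski \cite{BB} in the parabolic case, and the case of Theorem~\ref{T:rules}(b) in which $P$ is the augmentation ideal is covered by the work of Knop \cite{Kn}. An analytic counterpart of Theorem~\ref{T:main}(c), for wave front sets of representations of nilpotent Lie groups, is due to Budde--Weich \cite{BW}. Primitive quotients of semisimple enveloping algebras were reduced modulo $p$ by Premet \cite{PrP}, and supports over the $p$-centre are a familiar tool for $D$-modules \cite{Ko,Bi}. For the modular representations of non-reductive Lie algebras see \cite{MSTT,SM}. To our knowledge Theorem~\ref{T:main} is new even for nilpotent $\g$.

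Our results have some limits. They do not classify $\Prim^1 U(\g)$. The map $\cJ$ is shown to be injective only under a hypothesis of classical type, inherited from \cite{LoOM}; see Remark~\ref{R:inj}. The statement about cycles is proved only for algebraic $\g$.

Section~\ref{S:prelim} fixes notation and collects preliminaries. Supports in positive characteristic are studied in \S\ref{S:supp}. In \S\ref{S:mackey} we define $\kappa$ and $\cJ$ and state Theorem~\ref{T:supp}, which is proved in \S\ref{S:proof} together with the theorems above.

\section{Asymptotic cones, primitive ideals, reduction modulo $p$ and elimination}\label{S:prelim}

\subsection{Associated varieties and asymptotic cones}\label{ss:notn}

All Lie algebras are finite dimensional. Algebraic groups are linear, and their Lie algebras are denoted by the corresponding gothic letters. Ideals are two-sided unless stated otherwise.

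For a left ideal $I$ of $U(\g)$, let $\gr I \sub S(\g)$ be its associated graded ideal for the PBW filtration, and let $\cVA(I) \sub \g^*$ be the zero set of $\gr I$. The cycle $\cZ(I)$ is the sum of the irreducible components of $\cVA(I)$ of maximal dimension, each weighted by the length of $S(\g)/\gr I$ at its generic point.

For $X \sub \g^*$, let $\mathbb I(X) \sub S(\g)$ be the ideal of functions vanishing on $X$. Viewing $S(\g)$ as the enveloping algebra of an abelian Lie algebra, we put
$$
\Cone(X) := \cVA(\mathbb I(X)), \qquad \cZ(X) := \cZ(\mathbb I(X)).
$$
The image of $X$ in $\h^*$, for a subalgebra $\h$, is denoted $X|_\h$.

\subsection{Primitive ideals}\label{ss:prim}

Every prime ideal $J$ of $U(\g)$ is an intersection of primitive ideals. Let $J^+$ be the intersection of the prime ideals that strictly contain $J$. Any ideal strictly containing $J$ contains a power of $J^+$. The Dixmier--M{\oe}glin equivalence \cite{Mo}, \cite[\S8.5]{Di} states that the following are equivalent:
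\begin{enumerate}
\item[(i)] $J$ is primitive;
\item[(ii)] $J^+ \ne J$;
\item[(iii)] every bimodule homomorphism from a nonzero ideal of $U(\g)/J$ to $U(\g)/J$ is multiplication by a scalar.
\end{enumerate}

For a subalgebra $\h$ and an ideal $I = \Ann E$ of $U(\h)$, the induced ideal $\Ind_\h^\g I$ is the annihilator of $U(\g) \otimes_{U(\h)} E$. It is the largest ideal contained in $U(\g)I$. If $\g = \Lie G$ with $G$ connected, then a left ideal is two-sided exactly when it is $G$-stable, and so
\begin{equation}\label{e:ind}
\Ind_\h^\g I = \bigcap_{g \in G} g \cdot (U(\g) I).
\end{equation}
By Conze's theorem \cite[Theorem 3.1]{Co}, $\Ind_\h^\g I$ is completely prime if $I$ is. For a character $\delta$ of $\h$ we put $I^\delta := \Ann(E \otimes \C_\delta)$.

Now let $\g$ be arbitrary. Embed $\g$ in some $\mathfrak{gl}_n$, and let $\hat G$ be the smallest closed subgroup of $\mathrm{GL}_n$ whose Lie algebra $\hat\g$ contains $\g$. It is connected, and every $\g$-submodule of a rational $\hat G$-module is $\hat G$-stable. In particular $\g$ is an ideal of $\hat\g$, and all ideals of $U(\g)$ are $\hat G$-stable. The image of $\hat G$ in $\mathrm{GL}(\g)$ is the adjoint algebraic group of $\g$. The next lemma is standard.

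\begin{lemma}\label{L:hull}
The primitive ideals of $U(\g)$ are exactly the ideals $\hat J \cap U(\g)$ with $\hat J \in \Prim U(\hat\g)$.
\end{lemma}

\begin{proof}
For an ideal $I$ of $U(\g)$, the left ideal $U(\hat\g)I$ is two-sided and meets $U(\g)$ in $I$. Hence $J = \hat J \cap U(\g)$ is prime whenever $\hat J$ is.

Suppose $\hat J = \Ann E$ with $E$ simple. Let $\theta : K \to U(\g)/J$ be a bimodule homomorphism from a nonzero ideal $K$ of $U(\g)/J$. Its graph is $\g$-stable and hence $\hat G$-stable. As $E$ is simple, $KE = E$ and no nonzero vector of $E$ is killed by $K$. Using $a\theta(b) = \theta(a)b$ for $a,b \in K$, we see that $\sum b_i e_i \mapsto \sum \theta(b_i) e_i$ is a well-defined $\hat\g$-endomorphism of $E$. It is a scalar, so $\theta$ is a scalar and $J$ is primitive.

Conversely let $J$ be primitive. No power of $J^+$ lies in $U(\hat\g)J$. So some primitive ideal $\hat J$ contains $J$ but not $J^+$, and then $\hat J \cap U(\g) = J$.
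\end{proof}

\subsection{Reduction modulo $p$}\label{ss:modp}

Any finite collection of algebraic groups, homomorphisms, closed subsets and left ideals has a model over a finitely generated subring $S \sub \C$. A statement holds \emph{for $S$ large} if it holds for every finitely generated subring containing some given one. A \emph{point} of $S$ is a homomorphism $\varphi : S \to k$, where $k$ is an algebraic closure of some $\F_p$. We write $G_k$, $\g_k$, $X_k$ for the specializations at $\varphi$, and $I_k$ for the left ideal of $U(\g_k)$ generated by the specializations of a finite generating set of $I$. For $S$ large these do not depend on the choices made.

For $S$ large, $p$ exceeds any given bound, and specialization at every point preserves the following (see \cite[\S\S8, 9, 17]{EGA}):
\begin{itemize}
\item sums, products and inclusions of given ideals;
\item inclusions and non-inclusions of closed subsets, their irreducible components and dimensions, and closures of images under morphisms;
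\item reducedness, smoothness of morphisms, and cycles of finitely generated modules over commutative algebras.
\end{itemize}
We use these facts without further comment.

A point $\varphi$ is \emph{rational} if $\varphi(S) \sub \F_p$. Every $S$ has rational points for infinitely many $p$. Indeed, $S$ maps to a ring of integers of a number field with finitely many primes inverted, and infinitely many primes split completely in that field.

\subsection{Elimination}\label{ss:elim}

Let $\h$ be a subalgebra of $\g$, and choose a basis $x_1,\dots,x_n$ of $\g$ such that $x_1,\dots,x_r$ is a basis of $\h$. For an integer $N \ge 1$, give $x_i$ degree $1$ if $i \le r$ and degree $N$ if $i>r$. This defines an algebra filtration of $U(\g)$ with associated graded algebra $S(\g)$. We write $\gr_N$ for the associated graded objects, so that $\gr_1 = \gr$.

\begin{lemma}\label{L:elim}
Let $I$ be a left ideal of $U(\g)$.
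\begin{enumerate}
\item[(a)] For all sufficiently large $N$ we have $\gr(I \cap U(\h)) = \gr_N(I) \cap S(\h)$.
\item[(b)] Fix $N$. For $S$ large and every point of $S$ we have $\gr_N(I_k) = (\gr_N I)_k$ and $(I \cap U(\h))_k = I_k \cap U(\h_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the PBW monomials first by their degree in $x_{r+1},\dots,x_n$, then by total degree, and then lexicographically. Call this order $\prec$. Let $\prec_N$ be the order that first compares the weighted degree and then uses $\prec$. For both orders, every monomial occurring in $[x_i,x_j]$ is smaller than $x_ix_j$. So the theory of Gr\"obner bases in \cite{KW} applies.

Let $B$ be a finite monic Gr\"obner basis of $I$ for $\prec$. An element whose leading monomial lies in $U(\h)$ lies itself in $U(\h)$. Thus $B \cap U(\h)$ is a Gr\"obner basis of $I \cap U(\h)$, and its symbols generate $\gr(I \cap U(\h))$.

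For $N$ large the elements of $B$ have the same leading monomials for $\prec$ and $\prec_N$. The monomials divisible by none of these give a basis of $U(\g)/I$, so $B$ is also a Gr\"obner basis for $\prec_N$. Hence the weighted symbols of $B$ form a Gr\"obner basis of $\gr_N I$ for $\prec$. Those lying in $S(\h)$ generate $\gr_N(I) \cap S(\h)$, and they are the symbols of $B \cap U(\h)$. This proves (a).

By Buchberger's criterion, a finite monic set is a Gr\"obner basis exactly when finitely many division identities hold. These are defined over $S$, for $S$ large, and so persist over $k$. Applying this to Gr\"obner bases for $\prec_N$ and for $\prec$ gives (b).
\end{proof}

\section{On supports of ideals in positive characteristic}\label{S:supp}

In this section $G$ is a connected algebraic group over $\C$. Then $\g_k = \Lie G_k$ is a restricted Lie algebra.

The $p$-centre $Z_p = Z_p(\g_k)$ is the central subalgebra of $U(\g_k)$ generated by the elements $x^p - x^{[p]}$. It is a polynomial algebra, and $U(\g_k)$ is a free $Z_p$-module of finite rank \cite{Ja}. The assignment $x^p - x^{[p]} \mapsto x^p$ is a $G_k$-equivariant isomorphism from $Z_p$ onto the subalgebra $S(\g_k)^p$ of $p$th powers. We use it to identify the maximal spectrum of $Z_p$ with $\g_k^*$ as a topological space, so that $\chi$ corresponds to the ideal generated by all $x^p - x^{[p]} - \chi(x)^p$.

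For a left ideal $I$ of $U(\g_k)$, let $\supp(I) \sub \g_k^*$ be the support of the $Z_p$-module $U(\g_k)/I$. It is the zero set of $I \cap Z_p$.

\begin{lemma}\label{L:cone}
Let $I$ be a left ideal of $U(\g_k)$ and let $X = \supp(I)$.
\begin{enumerate}
\item[(a)] If $p > N$, then $\gr_N I$ and $\gr_N \mathbb I(X)$ have the same zero set.
\item[(b)] If $X$ is irreducible of dimension $d$, and $U(\g_k)/I$ has length $\ell$ over $Z_p$ at the generic point of $X$, then $p^d \cZ(I) = \ell\, \cZ(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x_i^{[p]}$ has degree at most $N<p$, the symbol of $x_i^p - x_i^{[p]}$ is $x_i^p$. So the isomorphism $Z_p \cong S(\g_k)^p$ respects filtrations. The module $S(\g_k)/\gr_N I$ is finite over $S(\g_k)^p$, so the filtration on $U(\g_k)/I$ is a good filtration of a $Z_p$-module. The support and the cycle of the associated graded module do not depend on the choice of good filtration. Hence its support is the zero set of $\gr_N(I \cap Z_p)$. The radical of $I \cap Z_p$ corresponds to the ideal $\{f^p \mid f \in \mathbb I(X)\}$, and (a) follows.

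For (b), take $N=1$. By additivity of cycles, the cycle of $S(\g_k)/\gr I$ as an $S(\g_k)^p$-module is $\ell\,\cZ(X)$. On the other hand, restriction of scalars from $S(\g_k)$ to $S(\g_k)^p$ multiplies lengths along $d$-dimensional subvarieties by $p^d$.
\end{proof}

\begin{prop}\label{P:resind}
Let $H$ be a closed connected subgroup of $G$, and fix ideals $J \sub U(\g)$ and $I \sub U(\h)$. For $S$ large the following hold at every point $\varphi$ of $S$.
\begin{enumerate}
\item[(a)] $\supp((J \cap U(\h))_k)$ is the closure of $\supp(J_k)|_{\h_k}$.
\item[(b)] $\supp((\Ind_\h^\g I)_k)$ is the closure of $G_k \cdot \{\chi \in \g_k^* \mid \chi|_{\h_k} \in \supp(I_k)\}$.
\item[(c)] Let $\delta = \sum c_i \chi_i$, where $c_i \in \C$ and the $\chi_i$ are differentials of characters of $H$. Then
$$
\supp((I^\delta)_k) = \supp(I_k) + \sum \big(\varphi(c_i)^p - \varphi(c_i)\big)^{1/p}\chi_i.
$$
If all $\varphi(c_i)$ lie in $\F_p$, then twisting by $\delta$ fixes $Z_p(\h_k)$ pointwise.
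\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from Lemma~\ref{L:elim}(b) and the inclusion $Z_p(\h_k) \sub Z_p(\g_k)$. Part (c) follows from $\chi_i(x^{[p]}) = \chi_i(x)^p$.

For (b), put $L = U(\g)I$. We first express \eqref{e:ind} as an elimination. Write $\C[G]$ as a quotient of a polynomial algebra $S(E)$, and regard $E$ as an abelian Lie algebra. Then $\C[G] \otimes U(\g)$ is a quotient of $U(E \oplus \g)$. View its elements as regular maps $F: G \to U(\g)$, and define an algebra automorphism $\alpha$ by $(\alpha F)(g) = g \cdot F(g)$. The left ideal $\alpha(\C[G] \otimes L)$ consists of the maps with $F(g) \in g \cdot L$ for all $g$. So its preimage $\tilde L \sub U(E \oplus \g)$ satisfies
$$
\tilde L \cap U(\g) = \bigcap_{g \in G} g \cdot L.
$$
The left ideal $\tilde L$ is generated by equations for $G$ together with lifts of $\alpha(u_1),\dots,\alpha(u_s)$, where the $u_j$ generate $L$. Hence $\tilde L_k$ is obtained from $L_k$ by the same construction over $k$. As $G_k$ is reduced, Lemma~\ref{L:elim}(b) gives
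$$
(\Ind_\h^\g I)_k = \bigcap_{g \in G_k} g \cdot L_k.
$$

Intersecting with $Z_p$ gives $\bigcap_g g \cdot (L_k \cap Z_p)$. The ideals $g \cdot (L_k \cap Z_p)$ all contain the same power of their radicals. So the zero set of their intersection is the closure of $G_k \cdot \supp(L_k)$. Finally, by the PBW theorem there is an isomorphism of $Z_p(\g_k)$-modules
\begin{equation}\label{e:pbw}
U(\g_k)/L_k \cong \big(Z_p(\g_k) \otimes_{Z_p(\h_k)} U(\h_k)/I_k\big)^{\oplus p^{\dim G/H}},
\end{equation}
so $\supp(L_k)$ is the preimage of $\supp(I_k)$.
\end{proof}

We now return to characteristic zero.

\begin{dfn}
Let $I$ be an ideal of $U(\g)$ and let $X \sub \g^*$ be closed. We call $X$ \emph{a support} of $I$ if, for $S$ large, there is some point of $S$ with $\supp(I_k) = X_k$. We call $X$ \emph{the rational support} of $I$ if, for $S$ large, this equality holds at every rational point of $S$.
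\end{dfn}

Since rational points exist, the rational support is unique if it exists, and it is a support. An ideal may have several supports.

\begin{prop}\label{P:transfer}
Suppose that $X$ is a support of $I$.
\begin{enumerate}
\item[(a)] For every subalgebra $\h$ of $\g$, algebraic or not, $\cVA(I \cap U(\h)) = \Cone(X|_\h)$.
\item[(b)] If $X$ is irreducible of dimension $d$, then $\cZ(I) = m\,\cZ(X)$ for a positive integer $m$. For $S$ large, at any point with $\supp(I_k) = X_k$ the module $U(\g_k)/I_k$ has length $mp^d$ at the generic point of $X_k$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose $N$ so that Lemma~\ref{L:elim}(a) holds both for $I$ and for $\mathbb I(X)$. Then take $S$ large, so that in particular $p>N$, and take a point with $\supp(I_k) = X_k$. By Lemmas~\ref{L:elim}(b) and~\ref{L:cone}(a), the zero sets of $\gr_N I$ and $\gr_N \mathbb I(X)$ have the same specialization. Hence they are equal. By Lemma~\ref{L:elim}(a), the closures of their images in $\h^*$ are $\cVA(I \cap U(\h))$ and $\Cone(X|_\h)$ respectively.

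(b) In the same way Lemma~\ref{L:cone}(b) gives $\cZ(I) = m\,\cZ(X)$ with $m = \ell/p^d$. The number $m$ depends only on $I$ and $X$. Replacing $S$ by $S[1/p]$, we obtain such an expression for a second prime, so $m$ is an integer.
\end{proof}

\section{Reduction to reductive groups and the orbit method}\label{S:mackey}

\subsection{Reductive groups}\label{ss:red}

Let $R$ be a connected reductive group, and identify $\r$ with $\r^*$ by an invariant form. We use the following published results.

\smallskip\noindent
(R1) For $J \in \Prim U(\r)$, the variety $\cVA(J)$ is the closure of a nilpotent orbit \cite{Jo}. We denote this orbit by $\kappa(J)$. If $\cZ(J) = [\bar{\kappa(J)}]$, then $J$ is completely prime \cite[Theorem 1.2.2]{LoQS}.

\smallskip\noindent
(R2) Let $\O = R \cdot x$, let $x = x_s + x_n$ be the Jordan decomposition, and let $L$ be the centralizer of $x_s$. Let $\p = \l \oplus \u$ be a parabolic subalgebra. Then $R \cdot (x_s + \bar{L \cdot x_n} + \u) = \bar\O$, and $R \cdot (\bar{L \cdot x_n} + \u) = \Cone(\O)$ is the closure of a nilpotent orbit \cite{BK}. We denote this orbit by $\O^\flat$.

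\smallskip\noindent
(R3) Losev \cite{LoOM} attaches to each orbit $\O$ a filtered quantization of the algebra of functions on a finite cover of $\O^\flat$. The cover is trivial if $\O$ is nilpotent. The kernel $\cJ(\O)$ of the quantum comoment map is a completely prime primitive ideal. The construction is compatible with isomorphisms of groups, and $\cJ$ is injective if all simple factors of $\r$ are classical. (It is stated for semisimple groups; we let the centre of $\r$ act by the restriction of $\O$.)

\smallskip
It follows from (R3) that $\kappa(\cJ(\O)) = \O^\flat$, and that $\cZ(\cJ(\O)) = [\bar\O]$ if $\O$ is nilpotent.

\subsection{The reduction step}\label{ss:step}

Let $G$ be a connected algebraic group that is not reductive, and let $\n$ be the Lie algebra of its unipotent radical. Let $\z_2$ be the second term of the upper central series of $\n$, and let $\a$ be the centre of $\z_2$. Then $\a$ is an abelian ideal of $\g$. It contains the centre of $\n$ and is stable under all automorphisms of $G$.

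Fix $\nu \in \a^*$, with stabilizer $H$ in $G$. We say that an orbit $\O \sub \g^*$ \emph{lies over} $\nu$ if $\O|_\a = G \cdot \nu$. An ideal $J$ \emph{lies over} $\nu$ if $J \cap S(\a) = \mathbb I(G \cdot \nu)$. We now define a connected group $G'$ of smaller dimension, and an operation $\Xi$ from $G'$ to $G$ on subsets and on ideals. There are two cases.

\smallskip\noindent
\emph{Case 1: $H \ne G$ or $\ker\nu \ne 0$.} Put $G' = H^\circ/\exp(\ker\nu)$. The group $H$ acts on $G'$ by automorphisms, and the image of $\a$ is central in $\g'$. Call a subset of $\g'^* \sub \h^*$ \emph{admissible} if its elements restrict to $\nu$ on $\a$. Call an ideal of $U(\g')$ admissible if it contains $a - \nu(a)$ for all $a \in \a$. For admissible $X$ and $I$, define
$$
\Xi X := G \cdot \{\chi \in \g^* \mid \chi|_\h \in X\}, \qquad \Xi I := \Ind_\h^\g(\tilde I^{\,\delta}).
$$
Here $\tilde I$ is the preimage of $I$ in $U(\h)$ and $\delta = \frac12 \tr \ad_{\g/\h}$. Note that $\delta$ is $H$-invariant and vanishes on $\a$.

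\smallskip\noindent
\emph{Case 2: $H = G$ and $\ker\nu = 0$.} Then $\a = \C z$ is central in $\g$, where $\nu(z)=1$, and $\a$ is the centre of $\n$. The bracket is a nondegenerate form on $\z_2/\a$, so $\n = \z_2 + \c$, where $\c$ is the centralizer of $\z_2$ in $\n$. The ideal $\c/\a$ meets the centre $\z_2/\a$ of $\n/\a$ trivially, and so it is zero. Thus $\n = \z_2$ is a Heisenberg algebra, possibly of dimension one.

Let $G'$ be a Levi factor of $G$ and let $V$ be a $G'$-stable complement to $\a$ in $\n$. The pair $(G',V)$ is unique up to conjugacy. Let $A(V)$ be the Weyl algebra of the symplectic space $V$. Let $q : \g' \to \mathfrak{sp}(V) \sub A(V)$ be the homomorphism given by symmetrized quadratic elements, and let $q_0(y) \in S^2V$ be the symbol of $q(y)$. There are isomorphisms
\begin{equation}\label{e:weyl}
U(\g)/(z-1) \cong A(V) \otimes U(\g'), \qquad S(\g)/(z-1) \cong S(V) \otimes S(\g').
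\end{equation}
They send $v \in V$ to $v \otimes 1$, and they send $y \in \g'$ to $q(y) \otimes 1 + 1 \otimes y$ and to $q_0(y) \otimes 1 + 1 \otimes y$ respectively. In this case all subsets of $\g'^*$ and all ideals of $U(\g')$ are called admissible. For $G'$-stable $X$, let $\Xi X \sub \g^*$ be the subset corresponding to $V^* \times X$. Let $\Xi I$ be the preimage of $A(V) \otimes I$ in $U(\g)$.

\smallskip
The next two lemmas are the Mackey method, as developed in \cite[Chapter 5]{Di}, \cite{Du} and \cite{MR}. We include proofs because we need the identity \eqref{e:fibre} later.

\begin{lemma}\label{L:orbits}
The operation $\Xi$ maps the admissible $G'$-orbits onto the $G$-orbits lying over $\nu$. In Case~1 its fibres are the $H$-conjugacy classes, and $\dim \Xi\O' = \dim \O' + 2\dim G/H$. In Case~2 it is bijective, and $\dim \Xi \O' = \dim \O' + \dim V$.
\end{lemma}

\begin{proof}
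In Case~1, let $\chi|_\a = \nu$. For $a \in \a$, the element $\exp(a)$ sends $\chi$ to $\chi - \nu([a,\cdot\,])$, and the forms $\nu([a,\cdot\,])$ fill out $(\g/\h)^*$. So the $H$-orbit of $\chi$ is the full preimage of the $H$-orbit of $\chi|_\h$. In Case~2, the unipotent radical of $G$ acts on $V^* \times \g'^*$ by translations in the first factor, and $G'$ acts diagonally.
\end{proof}

\begin{lemma}\label{L:ideals}
Every primitive ideal of $U(\g)$ lies over some $\nu$, which is unique up to $G$-conjugacy. The operation $\Xi$ maps the admissible primitive ideals of $U(\g')$ onto the primitive ideals lying over $\nu$. In Case~1 its fibres are the $H$-conjugacy classes, and in Case~2 it is bijective. In both cases $\Xi$ preserves complete primeness.
\end{lemma}

\begin{proof}
Write $U = U(\g)$. Let $J$ be primitive, and regard $A = U/J$ as an $S(\a)$-module by right multiplication. The ideal $J \cap S(\a)$ is prime \cite[\S3.3]{Di}; let $Y$ be its zero set. The $\C[Y]$-torsion in $A$ is a $G$-stable left ideal, and hence an ideal. It is killed by a single nonzero element of $\C[Y]$, so it vanishes because $A$ is prime. A $G$-invariant rational function on $Y$ gives a bimodule homomorphism from a nonzero ideal of $A$ to $A$, so it is constant by \S\ref{ss:prim}. By Rosenlicht's theorem $Y$ has a dense orbit $\Omega = G \cdot \nu$. This proves the first assertion.

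In Case~2 the other assertions follow from \eqref{e:weyl}, because $A(V)$ is central simple and $A(V) \otimes B$ is a domain for every domain $B$. So assume that we are in Case~1. Complete primeness is preserved by Conze's theorem. Twisting by $\delta$ is an $H$-equivariant bijection on admissible ideals, so we may ignore it. Let $\m \sub S(\a)$ be the maximal ideal of $\nu$.

Choose a basis $y_1,\dots,y_c$ of a complement to $\h$ in $\g$, and choose $a_j \in \a$ with $\nu([a_j,y_i]) = \delta_{ij}$. Let $E$ be a $U(\h)$-module killed by $\m$. On $U \otimes_{U(\h)} E \cong \C[y_1,\dots,y_c] \otimes E$, the element $a_j - \nu(a_j)$ acts on leading terms as $\partial/\partial y_j$. By induction on the degree, every submodule is therefore induced from a submodule of $E$. In particular $\Xi$ preserves primitivity. Taking $E = U(\h)/U(\h)\m$, we see that every ideal $I$ of $U$ satisfies
\begin{equation}\label{e:fibre}
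I + U\m = U I_\nu, \qquad\text{where } I_\nu := (I + U\m) \cap U(\h).
\end{equation}
Here $I_\nu$ is an $H$-stable ideal of $U(\h)$. Since $\m U(\h) = U(\h)\m$, we have $I_\nu I'_\nu \sub (II')_\nu$ for any ideals $I$, $I'$.

Regard $U$ as a $G$-equivariant quasi-coherent sheaf on $\a^*$, with fibre $U/U\m$ at $\nu$. Let $Q \supseteq \m$ be an $H$-stable ideal of $U(\h)$. Then $UQ/U\m$ is the fibre of an equivariant subsheaf of $U|_\Omega$. By \eqref{e:ind}, $\Ind_\h^\g Q$ consists of the elements of $U$ whose restriction to $\Omega$ lies in this subsheaf. As $\Omega$ is locally closed in the affine space $\a^*$, these elements generate the subsheaf. Hence $(\Ind_\h^\g Q)_\nu = Q$.

For an ideal $P \supseteq \m$ of $U(\h)$ put $P^H = \bigcap_{h \in H} h \cdot P$, a finite intersection. Then $\Ind_\h^\g P = \Ind_\h^\g P^H$. If $P$ is proper, then this ideal lies over $\nu$. If $P$ is prime, then the conjugates of $P$ are the minimal primes over $(\Ind_\h^\g P)_\nu = P^H$. This gives the statement about fibres.

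It remains to prove surjectivity. With $J$ as above, torsion-freeness of $A$ gives $J = \Ind_\h^\g J_\nu$. We have $(\Ind_\h^\g Q)(\Ind_\h^\g Q') \sub UQQ'$, and $J$ is prime. So $J_\nu$ contains no product of two strictly larger $H$-stable ideals. Hence $J_\nu = P^H$ for a prime ideal $P$. If $P'$ is a prime ideal strictly containing $P$, then $\Ind_\h^\g P'$ strictly contains $J$, and so contains a power of $J^+$. It follows that $P' \supseteq (J^+)_\nu$. On the other hand $P \not\supseteq (J^+)_\nu$, since otherwise $J^+ \sub \Ind_\h^\g P = J$. Thus $P^+ \ne P$, and $P$ is primitive.
\end{proof}

\subsection{The maps $\kappa$ and $\cJ$}\label{ss:maps}

We define $\kappa$, $\cJ$ and $\O \mapsto \O^\flat$ for all connected $G$ by induction on $\dim G$. For $G$ reductive they are given in \S\ref{ss:red}. Otherwise we put
$$
\kappa(\Xi P) := \Xi\, \kappa(P), \qquad \cJ(\Xi\O') := \Xi\, \cJ(\O'), \qquad (\Xi\O')^\flat := \Xi(\O'^\flat).
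$$
By induction, the three maps commute with isomorphisms of groups and preserve the character by which a central subalgebra of $\n$ acts. So they preserve admissibility, and Lemmas~\ref{L:orbits} and~\ref{L:ideals} show that they are well defined. The same induction shows that $\cJ(\O) \in \Prim^1 U(\g)$ and $\kappa(\cJ(\O)) = \O^\flat$, and that the image of $\kappa$ is the set of orbits with $\O = \O^\flat$.

Iterating the reduction step, we can write any orbit or primitive ideal as $\O = \Xi \O_R$ or $J = \Xi J_R$. Here $R$ is a connected reductive subquotient of $G$, and $\Xi$ now denotes a composite of steps. This composite is defined on all $R$-stable subsets of $\r^*$ and on all ideals of $U(\r)$. The image of $\kappa$ consists of the orbits $\O$ for which $\O_R$ is nilpotent.

\begin{lemma}\label{L:dix}
If $G$ is solvable, then $\cJ(G \cdot f) = I(f)$.
\end{lemma}

\begin{proof}
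Recall that $I(f)$ is the annihilator of the module induced from the character $f|_\p + \frac12\tr\ad_{\g/\p}$ of any polarization $\p$ at $f$. The claim is clear for a torus, and we argue by induction on $\dim G$, taking $\nu = f|_\a$.

In Case~1, a polarization of $\h$ at $f|_\h$ is a polarization of $\g$ at $f$, by the dimension formula in Lemma~\ref{L:orbits}. So we may induce in stages. In Case~2, $G'$ is a torus and we may assume that $f|_V = 0$. Let $V_+$ be a $G'$-stable Lagrangian subspace of $V$. Then $\p = \g' \oplus V_+ \oplus \a$ is a polarization. On the vacuum vector of $A(V)/A(V)V_+$, the element $q(y)$ acts by $\frac12 \tr \ad_{\g/\p}(y)$. So the induced module is the tensor product of this $A(V)$-module with $\C_{f|_{\g'}}$.
\end{proof}

\begin{rmk}\label{R:inj}
Suppose that $\cJ(\O) = \cJ(\O_1)$. By Lemmas~\ref{L:orbits} and~\ref{L:ideals}, we can write $\O = \Xi\O_R$ and $\O_1 = \Xi\O_{1,R}$ with the same $\Xi$ and with $\cJ(\O_R) = \cJ(\O_{1,R})$. By (R3), $\cJ$ is therefore injective on the set of orbits for which all simple factors of $R$ are classical. For such $R$, the ideals $\cJ(\Xi\O_R)$ are exactly the images under $\Xi$ of the Losev--Premet ideals of $U(\r)$, by \cite[Theorem 1.2]{To}. So \cite[Theorem 1.1]{GTW} constructs all of them from ideals attached to rigid nilpotent orbits.
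\end{rmk}

Here is the result from which the theorems of the introduction are deduced. Part (a) characterizes $\kappa$ without reference to the reduction steps.

\begin{theorem}\label{T:supp}
Let $G$ be a connected algebraic group.
\begin{enumerate}
\item[(a)] Every $J \in \Prim U(\g)$ has rational support $\bar{\kappa(J)}$.
\item[(b)] For every orbit $\O \sub \g^*$ there is an ideal of $U(\g)$ that has both $\bar\O$ and $\bar{\O^\flat}$ as supports.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem~\ref{T:supp} and of the main results}\label{S:proof}

\subsection{Preliminary observations}

The operation $\Xi$ on subsets is defined over $k$ by the same formulas as over $\C$.

\begin{lemma}\label{L:step}
Let $I$ be an admissible ideal of $U(\g')$. For $S$ large and every point of $S$, the set $\supp((\Xi I)_k)$ is the closure of $\Xi \supp(I_k)$.
\end{lemma}

\begin{proof}
In Case~1, $2\delta$ is the differential of a character of $H$. So twisting by $\delta$ does not change supports, by Proposition~\ref{P:resind}(c), and the claim is Proposition~\ref{P:resind}(b).

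In Case~2, the $p$-map vanishes on $\n_k$ for large $p$. The algebra $A(V_k)$ is free of rank $p^{\dim V}$ over its centre, which is generated by the $v^p$ with $v \in V_k$. For $y \in \mathfrak{sp}(V_k)$, the element $q(y)^p - q(y^{[p]})$ is central and even, with symbol $q_0(y)^p$. So it is a quadratic polynomial in the $v^p$, determined by $q_0(y)$, plus a constant. This constant is a $p$-semilinear function of $y$ that is invariant under $\mathrm{Sp}(V_k)$, and hence it is zero.

Consequently the first isomorphism in \eqref{e:weyl} identifies $Z_p(\g_k)/(z^p-1)$ with the tensor product of the centre of $A(V_k)$ and $Z_p(\g'_k)$. It does so by the Frobenius twist of the second isomorphism. The support of $A(V_k) \otimes U(\g'_k)/I_k$ is $V_k^* \times \supp(I_k)$, as required.
\end{proof}

\begin{lemma}\label{L:base}
Theorem~\ref{T:supp}(a) holds for a reductive group $R$.
\end{lemma}

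\begin{proof}
The ideal $J$ has a central character, so it contains the annihilator of a Verma module. That is, $J \supseteq \Ind_\b^\r(\Ann \C_\lambda)$ for a Borel subalgebra $\b$ and a character $\lambda$ of $\b$. Take $S$ large and consider a rational point. By Proposition~\ref{P:resind}(c), $\Ann\C_\lambda$ has support $\{0\}$. So by Proposition~\ref{P:resind}(b), $\supp(J_k)$ lies in the nilpotent cone $R_k \cdot \b_k^\perp$.

The nilpotent cone has finitely many orbits, and so each of them is stable under dilations. Thus the $R_k$-stable closed set $\supp(J_k)$ is a cone. By Lemmas~\ref{L:cone}(a) and~\ref{L:elim}(b) it equals $\cVA(J)_k$, and (R1) completes the proof.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem~\ref{T:supp}]
Part (a) follows from Lemmas~\ref{L:step} and~\ref{L:base} by induction on $\dim G$.

For (b), write $\O = \Xi\O_R$ with $\O_R = R \cdot x$, and use the notation of (R2). The element $x_s$ is a character of $\l$, so $x_s = \sum c_i\chi_i$ with the $\chi_i$ differentials of characters of $L$. By (R3) there is a primitive ideal $I_L$ of $U(\l)$ with $\kappa(I_L) = L \cdot x_n$. Choose a finitely generated ring $S_0$ that contains the $c_i$ and is large enough for Lemma~\ref{L:base} to apply to $I_L$. Choose $t \in \C$ transcendental over $S_0$. Pull $I_L^{\,tx_s}$ back to $U(\p)$, and put
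$$
I := \Xi \Ind_\p^\r (I_L^{\,tx_s}).
$$

Let $S \supseteq S_0[t]$ be large, and let $\varphi$ be a point of $S$ with $\varphi(S_0) \sub \F_p$. Define $\tau \in k$ by $\tau^p = \varphi(t)^p - \varphi(t)$. Since $\varphi(c_i) \in \F_p$, Proposition~\ref{P:resind}(c) shows that twisting by $tx_s$ translates supports by $\tau x_s$. By Proposition~\ref{P:resind}(b) and Lemma~\ref{L:step}, $\supp(I_k)$ is the closure of
$$
\Xi\big(R_k \cdot (\tau x_s + (\bar{L \cdot x_n})_k + \u_k)\big).
$$
By (R2) this closure is $(\bar\O)_k$ if $\tau = 1$, and is $(\bar{\O^\flat})_k$ if $\tau = 0$.

It remains to show that both values of $\tau$ occur. As $S$ is a finitely generated domain over $S_0[t]$, there is a nonzero $g \in S_0[t]$ such that every homomorphism $S_0[t] \to k$ not killing $g$ extends to $S$. Choose a rational point of $S_0$ with $p > \deg g$ that does not kill the leading coefficient of $g$. Some element of $\F_p$ is not a root of the reduction of $g$, and sending $t$ to it gives $\tau = 0$. The polynomial $T^p - T - 1$ is irreducible over $\F_p$ of degree $p$, so none of its roots is a root of the reduction of $g$. Sending $t$ to one of them gives $\tau = 1$.
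\end{proof}

Theorem~\ref{T:supp} and Proposition~\ref{P:transfer}(a) give, for every subalgebra $\h$ of $\g$,
\begin{equation}\label{e:key}
\cVA(J \cap U(\h)) = \Cone(\kappa(J)|_\h), \qquad \Cone(\O|_\h) = \Cone(\O^\flat|_\h).
\end{equation}
Proposition~\ref{P:transfer}(b) gives the positive integers $m(J)$. We now compare these across one reduction step.

\begin{prop}\label{P:mult}
Let $J = \Xi P$ for an admissible $P \in \Prim U(\g')$. Then $m(J) \ge m(P)$. Equality holds in Case~2. It also holds in Case~1 if every $h \in H$ fixing $\kappa(P)$ fixes $P$.
\end{prop}

\begin{proof}
Put $\O' = \kappa(P)$ and $\O = \Xi\O'$, and work at a rational point of a large ring $S$. Let $\ell$ and $\ell'$ be the lengths of $U(\g_k)/J_k$ and $U(\g'_k)/P_k$ at the generic points of their supports. Then $\ell = m(J)p^{\dim\O}$ and $\ell' = m(P)p^{\dim\O'}$. In Case~2, the proof of Lemma~\ref{L:step} gives $\ell = p^{\dim V}\ell'$, and Lemma~\ref{L:orbits} gives $m(J) = m(P)$.

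In Case~1, let $c = \dim G/H$, $\Omega = G \cdot \nu$ and $A = U(\g_k)/J_k$. Put $Q = \bigcap_{h \in H} h \cdot P$, and let $\ell''$ be the length of $U(\g'_k)/Q_k$ at the generic point of $\O'_k$. We claim that $\ell = p^{2c}\ell''$.

Under right multiplication by $S(\a_k)$, the algebra $A$ is a $G_k$-equivariant sheaf on $\bar\Omega_k$. So it is flat over the smooth homogeneous space $\Omega_k$. It is then also flat over the Frobenius twist of $\Omega_k$, which is locally closed in the spectrum of $Z_p(\a_k)$. The map $\O_k \to \Omega_k$ is smooth. Hence the fibre $A \otimes_{Z_p(\a_k)} k$ at $\nu$ has length $\ell$ along each component of the fibre of $\O_k$. One such component is $\{\chi \mid \chi|_{\h_k} \in \O'_k\}$.

The Frobenius map of $\Omega_k$ has degree $p^c$. So by flatness $A \otimes_{Z_p(\a_k)} k$ has a filtration by $Z_p(\g_k)$-modules with $p^c$ factors, each isomorphic to $A/A\m$. The proof of Lemma~\ref{L:ideals} shows that $J_\nu = \tilde Q^{\,\delta}$. The identity \eqref{e:fibre} specializes to $k$, and so $A/A\m$ is induced from $U(\h_k)/(\tilde Q^{\,\delta})_k$. By \eqref{e:pbw} and Proposition~\ref{P:resind}(c), its length along the chosen component is $p^c\ell''$. This proves the claim.

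Since $\dim\O = \dim\O' + 2c$, we obtain $m(J)/m(P) = \ell''/\ell'$. This is at least $1$, because $Q \sub P$. Finally, $Q$ contains the product of the distinct conjugates of $P$. Under the last hypothesis, the conjugates other than $P$ are supported on closures of orbits that differ from $\O'$ and have the same dimension. They become the unit ideal at the generic point of $\O'_k$, and so $\ell'' = \ell'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:alg}]
Part (a) follows from Theorem~\ref{T:supp}(a) and Proposition~\ref{P:transfer}. For (b), the inclusion $J \sub J'$ gives $\supp(J'_k) \sub \supp(J_k)$ for $S$ large, and we apply Theorem~\ref{T:supp}(a) at a rational point. For (c), we have $\cVA(\cJ(\O)) = \Cone(\O^\flat) = \Cone(\O)$ by \eqref{e:key}. The remaining statements in (c) hold by the definition of $\cJ$ and Lemma~\ref{L:dix}.

For (d), let $\O = \O^\flat$. We saw in \S\ref{ss:maps} that $\kappa(\cJ(\O)) = \O$. We show that $m(\cJ(\O)) = 1$ by induction on $\dim G$, the reductive case being noted in \S\ref{ss:red}. Write $\O = \Xi\O'$ with $\O' = \O'^\flat$, and put $P = \cJ(\O')$. In Case~1, an element of $H$ that fixes $\kappa(P) = \O'$ also fixes $P$. So in both cases Proposition~\ref{P:mult} gives $m(\cJ(\O)) = m(P) = 1$.

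Finally, suppose that $m(J) = 1$ and write $J = \Xi J_R$. Then $m(J_R) = 1$ by Proposition~\ref{P:mult}. So $J_R$ is completely prime by (R1), and $J$ is completely prime by Lemma~\ref{L:ideals}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rules}]
Part (a) is contained in \eqref{e:key}. For (b), Theorem~\ref{T:supp}(a) and Proposition~\ref{P:resind}(b) show that the closure of $G \cdot \{\chi \mid \chi|_\h \in \kappa(P)\}$ is the rational support of $\Ind_\h^\g P$. Now apply Proposition~\ref{P:transfer}(a).

For (c), the annihilator of $E \otimes E'$ in $U(\g \oplus \g)$ is $J \otimes U(\g) + U(\g) \otimes J'$. This ideal has rational support $\bar{\kappa(J)} \times \bar{\kappa(J')}$. Apply Proposition~\ref{P:transfer}(a) to the diagonal subalgebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\hat G$ be as in \S\ref{ss:prim}. The $G$-orbits in $\g^*$ are exactly the sets $\hat\O|_\g$ with $\hat\O \in \hat\g^*/\hat G$.

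(a) By Lemma~\ref{L:hull} we have $J = \hat J \cap U(\g)$ with $\hat J$ primitive. By \eqref{e:key}, $\cVA(J)$ is the asymptotic cone of the orbit $\kappa(\hat J)|_\g$.

(b) Write $\O = \hat\O|_\g$ and put $J = \cJ(\hat\O) \cap U(\g)$. This ideal is completely prime, and it is primitive by Lemma~\ref{L:hull}. By \eqref{e:key},
$$
\cVA(J) = \Cone(\hat\O^\flat|_\g) = \Cone(\hat\O|_\g) = \Cone(\O).
$$

(c) If $\g$ is solvable then so is $\hat G$. Extend $f$ to $\hat f \in \hat\g^*$. As $\g$ is an ideal of $\hat\g$, the ideal $I(\hat f) \cap U(\g)$ is the intersection of the $\hat G$-conjugates of $I(f)$ \cite[\S6.5]{Di}. All ideals of $U(\g)$ are $\hat G$-stable, so this intersection is $I(f)$. By Lemma~\ref{L:dix}, $I(f)$ is therefore the ideal constructed in (b) from $\hat\O = \hat G \cdot \hat f$.
\end{proof}

\end{document}
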